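# Matching a random graph against an arbitrary graph in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G be an Erdős–Rényi graph of average degree d ≥ n^{Ω(1)}. We give a polynomial-time algorithm that, with high probability over G, aligns G with *every* graph H having O(nd) edges, to within εnd of the maximum number of common edges. The graph H may be chosen after seeing G, and a small constant fraction of the edges of G may be corrupted. Consequently, correlated random graphs with any constant correlation can be matched in polynomial time even after an adversary edits a constant fraction of the edges of both. Below a small constant density, the results also hold for unknown inhomogeneous edge probabilities. The algorithm guesses a constant number of vertices and then performs list decoding with the noncommutative Grothendieck inequality.

## 1. Introduction

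For graphs G, H on [n] and a permutation π, let

$$\mathrm{ov}_{G,H}(\pi)=\#\{uv\in E(G):\pi(u)\pi(v)\in E(H)\}.$$

Graph matching asks to maximize this overlap. Equivalently, it asks for the graph edit distance e(G)+e(H)−2 max ov.

### Previous results

*Random noise.* Ding and Li [DL2] match correlated Erdős–Rényi graphs of degree n^{Ω(1)} in polynomial time at every constant correlation ρ. Huang, Jiao, Li and Li [HJLL] prove an analogue for dense random geometric graphs. Mao, Wu, Xu and Yu [MWXY] also handle sparser Erdős–Rényi graphs when ρ² exceeds Otter's constant, about 0.338. For unknown inhomogeneous edge probabilities, Ding, Fei and Wang [DFW] require correlation 1−O(log⁻² n).

*Adversarial noise.* Ding and Li [DL1, DL2] ask for algorithms that are robust to the modelling assumptions. Ameen and Hajek [AH] study corruption from the information-theoretic side. The best efficient result I know is due to Li [Li1]. It matches correlated Gaussian matrices when an adversary changes a δn × δn principal minor with δ = o(log⁻²⁰ n). This is a vanishing fraction of the entries, in a restricted pattern.

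*Worst-case inputs.* Arora, Frieze and Kaplan [AFK] approximate the optimum within εn² in time n^{O(ε⁻² log n)}. Dahan, Grohe, Neuen and Novotný [DGNN] replace log n by the VC dimension, which is Θ(log n) for almost all graphs. O'Donnell, Wright, Wu and Zhou [OWWZ] show that robust isomorphism of sparse graphs is hard under Feige's R3XOR hypothesis. By Babai, Erdős and Selkow [BES], almost every graph can be tested efficiently for *exact* isomorphism against every other graph.

### New results

Throughout, a ∈ (0,1) is fixed, n^{a−1} ≤ q ≤ 1/2, and d = nq. Call a random graph **q₀-admissible** if its edges are independent with probabilities p_{uv} ≤ q, and either all p_{uv} = q or q ≤ q₀. Thus G(n,q) is always admissible. The algorithms know q but not the p_{uv}. "Whp" means with probability 1−o(1).

**Theorem 1.** For all a, ε ∈ (0,1) there are δ, q₀ > 0 and a randomized polynomial-time algorithm with the following property. Let G be q₀-admissible. Whp, simultaneously for

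- every graph G′ that differs from G in at most δnd edges, and
- every graph H on [n] with at most nd/ε edges,

the algorithm, given (G′,H), outputs with probability at least 1−e⁻ⁿ a permutation π̂ with

$$\mathrm{ov}_{G,H}(\hat\pi)\ \ge\ \max_\pi \mathrm{ov}_{G,H}(\pi)-\varepsilon nd .$$

For q = 1/2 the condition on H is vacuous. So **for almost every graph, its edit distance to every other graph can be approximated within εn² in polynomial time.**

In the *correlated model* there is a hidden permutation π\*. The pairs (G_{uv}, H_{π\*(u)π\*(v)}) are independent over uv. Both coordinates are Bernoulli(p_{uv}), and their correlation is at least ρ.

**Theorem 2.** For all a ∈ (0,1) and ρ, κ, η ∈ (0,1] there are δ, q₀ > 0 such that the following holds in the correlated model whenever G is q₀-admissible and all p_{uv} ≥ κq. An adversary who sees (G,H,π\*) produces G′ and H′.

1. Suppose the adversary edits at most δnd edges of G and at most tnd edges of H, where t ≤ 1. Then a polynomial-time algorithm given (G′,H′) whp recovers π\* on all but (η + 8t/(κρ))n vertices.
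2. Suppose the adversary edits at most δd edges at each vertex of each graph. Then a polynomial-time algorithm given (G′,H′) whp recovers π\* exactly.

The theorem of [DL2] is the case of part 2 with no edits and all p_{uv} equal. Applying part 2 to the signs of the matrix entries improves δ = o(log⁻²⁰ n) in [Li1] to a constant. Theorem 2 also covers block models and graphons with comparable edge probabilities and degree between n^a and q₀n, at every constant correlation.

The exponent of the running time depends on the fixed parameters, and I do not optimize it. Low-degree evidence [DDL, Li2] suggests that neither constant correlation nor polynomial degree can be dropped in general, even for random noise.

### Method

With a constant number of correctly guessed vertices, each graph yields a tuple of matrices. Any good alignment approximately conjugates one tuple to the other. The tuple from G is *rigid*: it is almost uncorrelated with its images under linear maps of zero diagonal. We may therefore relax permutations to orthogonal matrices, over which the problem can be approximated. The large entries of a few orthogonal solutions give O(1) candidate images per vertex, and we optimize over these. The argument never uses a distribution for H.

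Seed guessing is used in [DL2], neighbourhoods of seeds in [MX, DL2], and multiplication by seed columns in [HJLL]. Rigidity is a weak form of quantum expansion, and the trace comparison in Lemma 7 follows an idea from that theory (see [P]). The decomposition in Lemma 3 follows [FK, NRV], and its use for list decoding is in the spirit of [JST]. Section 6 uses subspace enumeration [ABS] and the rounding idea of [AFK].

## 2. Preliminaries

Graphs are identified with their adjacency matrices. We write J for the all-ones matrix, ∘ for the entrywise product and ‖·‖ for the operator norm. A *contraction* is a real matrix of norm at most 1. For tuples U = (U_i) and V = (V_i) of N × N matrices, put

$$\langle U,V\rangle=\sum_i\operatorname{tr}(U_i^TV_i),\qquad \|U\|_F^2=\langle U,U\rangle,\qquad XUY=(XU_iY)_i .$$

We use symmetrization, the contraction principle and the Sudakov–Fernique inequality [LT], together with three further results.

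**(T1)** [NRV] There is an absolute constant c\* > 0 and a polynomial-time algorithm that, given a bilinear form on pairs of real N × N matrices, finds orthogonal X, Y attaining at least c\* times its maximum over orthogonal pairs. By convexity, this is also its maximum over pairs of contractions. We ignore any failure probability, which repetition makes exponentially small.

**(T2)** [LLV, Theorem 2.1] Let A be an N-vertex graph with independent edges of probabilities at most Δ/N. With probability at least 1−1/N the following holds. If A′ is obtained by deleting the edges at any set of at most 10N/Δ vertices, and A′ has maximum degree Δ′, then ‖A′−EA‖ ≤ C(√Δ+√Δ′).

**(T3)** [T, BLM] If S ⊂ {±1}^k has measure at least 1/2, then a uniform sign vector is within Euclidean distance t of conv S with probability at least 1−2e^{−t²/16}. Also, a convex ξ-Lipschitz function of independent [−1,1]-valued variables has variance at most 4ξ².

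Couple G ⊂ G⁺ with G⁺ ~ G(n,q). Whp G has maximum degree at most 2d, and ‖G⁺−qJ‖ ≤ 3√d [V]. We include these properties in every high-probability event for G. They imply, for all vertex sets S, T and all vectors x ≥ 0,

$$1_S^TG1_T\le q|S||T|+3\sqrt{d|S||T|},\tag{1}$$

$$\|Gx\|_2\le q\sqrt n\,\|x\|_1+3\sqrt d\,\|x\|_2 .\tag{2}$$

## 3. Rigid tuples can be list decoded

Define

$$\lambda(U)=\sup\{\langle U,ZUZ'\rangle:\ Z,Z'\text{ contractions},\ Z\text{ has zero diagonal}\}.$$

We think of U as rigid when λ(U) is small. Padding all matrices with zero rows and columns does not change λ. Also,

$$|\lambda(U)-\lambda(U')|\le(\|U\|_F+\|U'\|_F)\,\|U-U'\|_F.\tag{3}$$

**Lemma 3.** There is an absolute c > 0 such that for each γ ∈ (0,1) a polynomial-time algorithm does the following. Given tuples U, V with ‖U‖_F, ‖V‖_F ≤ 1, it outputs 𝓛 ⊂ [N]² with at most Λ = O(γ⁻⁶) pairs in each row and each column. If λ(U) ≤ cγ², then

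$$|\langle V,P^TUQ\rangle|\le\gamma$$

for every partial permutation matrix P that vanishes on 𝓛 and every contraction Q.

*Proof.* Put ζ = c\*γ/2 and R₀ = V. At step t, apply (T1) to the form ⟨R_t, XᵀUY⟩, obtaining X_t and Y_t. If the value is below ζ, stop. Otherwise set R_{t+1} = R_t − ζX_tᵀUY_t.

Each update lowers ‖R_t‖_F² by at least ζ². So we stop after T ≤ ζ⁻² updates, with

$$V=R_T+\zeta\sum_{t<T}X_t^TUY_t ,$$

and |⟨R_T, XᵀUY⟩| ≤ γ/2 for all contractions X, Y.

Put τ = γζ/8. Let 𝓛 consist of the positions where some X_t has an entry of absolute value greater than τ. Each row and column contains at most T/τ² = O(γ⁻⁶) such positions.

Assume λ(U) ≤ τ, and let P vanish on 𝓛. The contraction Z = X_tPᵀ has diagonal entries of absolute value at most τ, and its off-diagonal part has norm at most 2. Therefore

$$|\langle X_t^TUY_t,P^TUQ\rangle|=|\langle U,ZUQY_t^T\rangle|\le2\lambda(U)+\tau\le3\tau .$$

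Hence |⟨V, PᵀUQ⟩| ≤ γ/2 + 3τ/ζ ≤ γ. ∎

## 4. Random tuples are rigid

In this section C is an absolute constant, and K is fixed while the dimension tends to infinity. Let β(U,V) be the supremum of ⟨U, ZVZ′⟩ over all contractions Z, Z′. It is a seminorm in each argument and is at most ‖U‖_F‖V‖_F.

**Lemma 4.**

(a) Suppose the rows (U_i(u,·))_i are independent over u, and let U′ be an independent copy of U. Then Eλ(U) ≤ 4Eβ(U,U′).

(b) Suppose U is a linear function of independent [−1,1]-valued variables, with Lipschitz constant o(1) and E‖U‖_F² = O(1). Then λ(U) − Eλ(U) → 0 in probability.

*Proof.* (a) Let Π project onto a uniformly random set of coordinates. If Z has zero diagonal, then Z = 4E_Π[ΠZ(I−Π)]. So λ(U) ≤ 4E_Π β(ΠU, (I−Π)U). For fixed Π, replacing (I−Π)U by (I−Π)U′ preserves the joint law. Finally, β(ΠU, (I−Π)U′) ≤ β(U,U′).

(b) Each quadratic form ‖U‖_F² + ⟨U,ZUZ′⟩ is positive semidefinite. So f(U) = (‖U‖_F² + λ(U))^{1/2} is a seminorm, and f(U) ≤ √2‖U‖_F. By (T3), f(U) and ‖U‖_F both have variance o(1). They have bounded second moments, and λ(U) = f(U)² − ‖U‖_F². ∎

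**Lemma 5 (dense tuples).** Let A be an n × n matrix with independent mean-zero entries in [−1,1]. Fix f₁,…,f_K, g₁,…,g_K ∈ [−1,1]ⁿ such that Γ = K⁻¹Σf_if_iᵀ and Γ′ = K⁻¹Σg_jg_jᵀ have Frobenius norm at most 2n/√K. Then the tuple

$$U_{ij}=\operatorname{diag}(f_i)\,A\,\operatorname{diag}(g_j)/(Kn)$$

satisfies λ(U) ≤ C/√K whp.

*Proof.* By Lemma 4 it suffices to bound Eβ(U,U′), where U′ is built from an independent copy A′. We have

$$\langle U,ZU'Z'\rangle=n^{-2}\langle A,XA'Y\rangle,\qquad X=\Gamma\circ Z,\quad Y=\Gamma'\circ Z'.$$

The matrix X is an average of the contractions diag(f_i)Z diag(f_i), so it is a contraction. So is Y. For two such pairs,

$$\|XA'Y-\tilde XA'\tilde Y\|_F\le\|A'\|\,(\|X-\tilde X\|_F+\|Y-\tilde Y\|_F).$$

Condition on A′. By symmetrization and contraction, we may replace A by a standard Gaussian matrix Ξ at the cost of a constant factor. Sudakov–Fernique then gives

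$$E_A\sup\langle A,XA'Y\rangle\le C\|A'\|\Big(E\sup_Z\langle \Xi\circ\Gamma,Z\rangle+E\sup_{Z'}\langle \Xi\circ\Gamma',Z'\rangle\Big).$$

Since ‖Z‖_F ≤ √n, each expectation on the right is at most 2n^{3/2}/√K. As E‖A′‖ ≤ C√n, the lemma follows. ∎

The sparse analogue needs a moment bound that remains valid at bounded degree.

**Lemma 6.** Let S be an N × N matrix with independent entries, equal to each of ±1 with probability q/2 and to 0 otherwise. Assume Δ = Nq ≥ 1. *Trim* S by zeroing every row and column with more than 2Δ nonzero entries, and call the result S̃. Then:

- E‖S−S̃‖_F² ≤ 4N;
- whp ‖S̃‖ ≤ C√Δ;
- whp over the support of S, E[‖S̃‖^{2k} | supp S] ≤ (C√Δ)^{2k} for k = ⌈log N⌉.

*Proof.* The number X of nonzero entries in a row satisfies X·1{X>2Δ} ≤ 2(X−Δ)²/Δ. This gives the first claim.

Each row is trimmed with probability at most 1/Δ. By Chernoff's bound, whp at most 10N/Δ rows are trimmed; if Δ > √N, whp none is. The same holds for columns. Apply (T2) to the two bipartite graphs formed by the positive and by the negative entries. They have the same expectation, so subtracting gives the second claim.

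For the third claim, fix a support for which ‖S̃‖ ≤ C√Δ holds for at least half of the sign choices. If Δ ≤ log⁴N, also require that in the bipartite support graph any j ≤ 2log¹²N vertices span at most 2j edges. This requirement fails with probability at most Σ_j (2N)^j (j²q)^{2j} = o(1).

By (T3), except with conditional probability 2exp(−(log⁴N)/16), we can write S̃ = S₀ + B. Here ‖S₀‖ ≤ C√Δ, while B is supported within supp S̃, has entries bounded by 2, and satisfies ‖B‖_F ≤ log²N. If Δ > log⁴N, then ‖B‖ ≤ √Δ.

Otherwise use the Schur bound: the squared norm of a matrix is at most the product of its largest absolute row sum and its largest absolute column sum. The entries of B smaller than 1/Δ in absolute value form a matrix of norm at most 2. At most log¹²N entries remain. Every subgraph of the graph they form has a vertex of degree at most 4, so that graph has an orientation with out-degrees at most 4. These entries therefore split into two matrices, one with at most 4 nonzero entries per row and one with at most 4 per column. Each has norm at most √(8·4Δ).

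So ‖S̃‖ ≤ C√Δ outside the exceptional event. That event contributes o(1) to the moment, because ‖S̃‖ ≤ N always. ∎

**Lemma 7 (sparse tuples).** Let M be a Km × Km matrix of independent Bernoulli variables with means at most q, and suppose ω = mq ≥ 1. Divide M into m × m blocks. Let U_{ij} be M/√(K²mω) with all blocks except block (i,j) set to zero. Then whp, as m → ∞,

$$\lambda(U)\le C\,(K^{-1/2}+\omega^{-1/2}+q^{1/2}).$$

*Proof.* Again it suffices to bound Eβ(U,U′). Since E‖U‖_F² ≤ 1 and ‖EU‖_F² ≤ q, centering both arguments costs O(√q). Symmetrize each argument, and use the contraction principle to raise all means to q. It remains to bound Eβ(S,S′)/(K²mω). Here S and S′ are independent matrices as in Lemma 6 with N = Km, regarded as tuples of blocks.

Trim S as a whole to get S̃. Trim each block of S′ separately to get blocks T_{ij}. By Lemma 6, this changes the normalized expectation by O(ω^{−1/2}).

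Condition on T and on supp S. Assume that ‖T_{ij}‖ ≤ C√ω for all i, j, and that the moment bound of Lemma 6 holds for S̃. The complementary event contributes o(1), by Cauchy–Schwarz.

Let W be the block matrix with blocks S̃_{ij} ⊗ T_{ij}. Write Z_i and Z′_j for the diagonal blocks of contractions Z and Z′. Then Σ‖Z_i‖_F² ≤ Km, and likewise for Z′. Hence

$$\langle\tilde S,ZTZ'\rangle=\sum_{i,j}\langle\tilde S_{ij},Z_iT_{ij}Z'_j\rangle\le Km\,\|W\|.$$

With k = ⌈log Km⌉, expand

$$\operatorname{tr}(WW^T)^k=\sum_{i_1,j_1,\dots,i_k,j_k}\operatorname{tr}\big(\tilde S_{i_1j_1}\tilde S_{i_2j_1}^T\cdots\tilde S_{i_1j_k}^T\big)\operatorname{tr}\big(T_{i_1j_1}T_{i_2j_1}^T\cdots T_{i_1j_k}^T\big).$$

The second trace is at most m(C√ω)^{2k} in absolute value. The first is a sum of monomials in independent signs, so its expectation is nonnegative. Therefore

$$E\|W\|^{2k}\le m(C\sqrt\omega)^{2k}\,E\operatorname{tr}(\tilde S\tilde S^T)^k\le Km^2\,(C\sqrt K\,\omega)^{2k}.$$

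Thus E‖W‖ ≤ C√K·ω, and the normalized contribution is at most C/√K. ∎

## 5. Constant-size candidate lists

The constant q₀ is fixed in §5.2, independently of §5.1. Put θ = 0 if q ≤ q₀ and θ = q otherwise. For a partial injection σ of [n], define

$$\mathrm{val}(\sigma)=\sum_{u\ne v\in\operatorname{dom}\sigma}(G_{uv}-\theta)H_{\sigma(u)\sigma(v)} .$$

For permutations, val = 2·ov − 2θe(H). Given lists L(u) ⊂ [n], let π_L be the restriction of π to {u : π(u) ∈ L(u)}.

**Proposition 8.** For a ∈ (0,1) and ε ≤ 1/2 there are constants δ, q₀, C′, Λ′ > 0 and a randomized polynomial-time procedure that outputs lists of size at most Λ′. Whp over a q₀-admissible G, the following holds for all G′, H as in Theorem 1 and all permutations π. With probability at least n^{−C′},

$$\mathrm{val}(\pi_L)\ge\mathrm{val}(\pi)-40\varepsilon nd .$$

The procedure samples a constant number of uniform vertices, called *seeds*, and guesses their images under π at random. The guesses are all correct with probability at least n^{−O(1)}, whatever the seeds are. So it suffices to prove success with probability at least 1/2 when the correct images are supplied.

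In the analysis we rename the vertices of H so that π is the identity. Each use of Markov's inequality is made with failure probability 0.01.

### 5.1 The case q > q₀

Here G ~ G(n,q). Choose γ small, then K large, then δ small, in terms of ε and q₀.

**Procedure.** Let A be the strictly upper triangular part of G − qJ, and let A′ be that of G′ − qJ. Sample seeds s₁,…,s_K, t₁,…,t_K. For F ∈ {A, A′, H}, define the tuple

$$U^F_{ij}(u,v)=F_{us_i}F_{uv}F_{t_jv}/(Kn),$$

using the guessed images of the seeds when F = H. These tuples have Frobenius norm at most 1.

For every α, α′ ∈ {±1}^K, apply Lemma 3 to U = U^{A′} and V = (α_iα′_jU^H_{ij}). Repeat with the lower triangular parts. Let L(u) contain every w such that (u,w) appears in some output. The lists have size at most 2·4^KΛ.

**Rigidity.** We analyse either triangular part. Whp the seeds are distinct. Let f_i be column s_i of A and let g_j be row t_j. For i ≠ i′ we have E⟨f_i,f_{i′}⟩² ≤ n, and likewise for the g_j. Since ‖Γ‖_F² = K⁻²Σ⟨f_i,f_{i′}⟩², the hypothesis of Lemma 5 holds whp.

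Zeroing these rows and columns of A gives a matrix independent of all the f_i and g_j. It changes the tuple by o(1) in Frobenius norm. By Lemma 5 and (3), λ(U^A) ≤ C/√K whp over G and the seeds jointly. So whp G is such that this bound holds for at least 99% of the choices of seeds. This property of G does not involve G′, H or π. Fix such a G.

Averaging over the seeds gives E‖U^A − U^{A′}‖_F² ≤ 9δ. By Markov's inequality and (3), we may assume ‖U^A − U^{A′}‖_F ≤ γ and λ(U^{A′}) ≤ cγ².

**The missed vertices carry little overlap.** Let T = {u : u ∉ L(u)}. Put M = A∘H, and let M_T be M with the rows outside T set to zero. Apply Lemma 3 with P = diag(1_T) and Q the identity. After replacing U^{A′} by U^A, we get

$$|\varphi^TM_T\psi|\le2\gamma n^2,\qquad \varphi=\frac1K\sum_i\alpha_iMe_{s_i},\quad\psi=\frac1K\sum_j\alpha'_jM^Te_{t_j}.\tag{4}$$

By bilinearity, (4) holds for all α, α′ ∈ [−1,1]^K.

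The convex set of all such φ has support function z ↦ K⁻¹Σ_i|⟨z,Me_{s_i}⟩|. Its expectation is the support function of {Mx/n : x ∈ [−1,1]ⁿ}. The Hausdorff distance between the two sets is the largest difference of their support functions over unit vectors z. By symmetrization and contraction, its expectation is at most

$$4E\Big\|\frac1K\sum_i\pm Me_{s_i}\Big\|_2\le4\sqrt{n/K},$$

where the signs are independent and uniform. The same holds for ψ. By Markov's inequality and (4), we may assume

$$|(Mx)^TM_T(M^Ty)|\le\gamma'n^4\quad\text{for all }x,y\in[-1,1]^n,\qquad\gamma'=2\gamma+800/\sqrt K.\tag{5}$$

Suppose ‖M_T‖ = ξn > 0, with top unit singular vectors satisfying M_Tx₀ = ξny₀. The entries of M lie in [−1,1], so the entries of x₀ and y₀ are at most 1/(ξ√n) in absolute value. Also y₀ is supported on T. Substituting x = ξ√n·x₀ and y = ξ√n·y₀ in (5) gives ξ⁵ ≤ γ′.

The sum M̄ of the matrices M for the two triangular parts is symmetric. Hence

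$$\mathrm{val}(\pi)-\mathrm{val}(\pi_L)=1_T^T\bar M(1+1_{T^c})\le4(\gamma')^{1/5}n^2\le\varepsilon q_0n^2\le\varepsilon nd .$$

### 5.2 The case q ≤ q₀

Here C, C₀, C₁, C₂, c₀ and c₁ depend only on a and ε. We then choose, in this order, γ small, K large, b small and δ ≤ ε small, and we set q₀ = b. The constant Λ of Lemma 3 depends only on γ.

Let ℓ be the largest integer with d^ℓ ≤ bn, so that 1 ≤ ℓ ≤ 1/a. Put

$$r=\Big\lceil \frac{n}{b\,d^{\ell+1}}\Big\rceil,\qquad m=rd^\ell,\qquad \nu=\frac mn,\qquad\omega=mq=\nu d .$$

Then r ≤ ⌈b⁻²⌉, ω ≥ 1/b and ω ≥ nq². Also ν ≤ b for large n. This is immediate if r = 1, and if r > 1 then ν ≤ 2/(bd).

**Procedure.**

1. Delete the edges of G′ at vertices of degree above 4d. Delete the edges of H at vertices of degree above d/ε². Keep the names G′ and H. Write B_F(u) for the ball of radius ℓ about u in a graph F.

2. Label each vertex *left* or *right* uniformly at random. Sample 2K independent r-tuples of seeds s₁,…,s_K, t₁,…,t_K. In H, use their guessed images.

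3. For F ∈ {G, G′, H}, define a tuple U^F of matrices with rows and columns indexed by [K] × [n]. The matrix U^F_{ij} has entry F_{uv}/√(K²mω) at position ((i,u),(j,v)) if s_i meets B_F(u) and t_j meets B_F(v). For F = G or G′ we also require that u is left and v is right. All other entries are zero. Apply Lemma 3 to U^{G′}/C₁ and U^H/C₁ to get 𝓛. If either tuple has norm above 1, output empty lists.

4. Let 𝒵(w) be the set of (i,z) such that wz ∈ H and s_i meets B_H(z). Call w *heavy* if |𝒵(w)| > C₂Kω. Let score(u,w) count the pairs (i,v) such that
   - uv ∈ G′ and s_i meets B_{G′}(v), and
   - ((i,v),(i,z)) ∈ 𝓛 for some (i,z) ∈ 𝒵(w).

5. Put h = c₁Kω/2 and k₀ = ⌈16ΛC₂K/c₁⌉. Let L(u) consist of the non-heavy w with score(u,w) ≥ h. Empty any list longer than k₀/ε.

**Step 1: the common graph.** At a vertex of G′-degree above 4d, most incident edges are not in G. So after the deletions, G′ differs from G in at most 5δnd edges. At most 2εn vertices of H have degree above d/ε², and they meet at most 4εnd edges of G.

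All balls in G, G′ and H now have size at most C₀d^ℓ. So a seed tuple meets a given ball with probability at most C₀ν.

Obtain I from G ∩ G′ ∩ H by repeatedly removing vertices of degree below εd. Then I contains all but 10εnd of the original common edges of G and H. It therefore suffices to prove

$$u\in L(u)\ \text{ for all but }4\varepsilon n\text{ vertices }u\text{ of }I.\tag{6}$$

Indeed, the loss in val is then at most 2(10+8)εnd.

By (1), the I-neighbourhood of any S ⊂ V(I) has size at least min(εn/2, ε²d|S|/36). Iterating gives |B_I(u)| ≥ c₀d^ℓ for all u ∈ V(I). So a seed tuple meets B_I(u) with probability at least c₀ν/2. Whp over the labels, each vertex of I has at least εd/3 I-neighbours on each side.

**Step 2: rigidity.** Form Û from U^G as follows. Zero row (i,u) if B_G(u) meets some s_{i′} with i′ ≠ i, or if some seed is at G-distance less than ℓ from u. Treat the columns in the same way, with t in place of s.

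Reveal the labels, the seeds, and all vertex pairs with an endpoint at distance less than ℓ from a seed. This determines which rows and columns survive. Whp each block has at most C₀m of each. The surviving entries correspond to distinct unrevealed vertex pairs, so they are independent Bernoulli variables, up to the common scale factor. After padding with zeros, Lemma 7 gives whp

$$\lambda(\hat U)\le C(K^{-1/2}+b^{1/2}).\tag{7}$$

As in §5.1, whp G is such that (7) holds with probability at least 0.99 over the labels and seeds.

We need one more high-probability property of G:

$$\text{any three vertices have at most }10b\omega\text{ common neighbours.}\tag{8}$$

The number of common neighbours is dominated by Bin(n,q³), and nq³ ≤ bω. If ω ≥ n^{0.1}, then (8) follows from Chernoff's bound. Otherwise nq³ ≤ n^{−0.35}, so a triple has 10 common neighbours with probability at most n^{−3.5}. This suffices because bω ≥ 1.

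Fix G with these properties. They do not involve G′, H or π. All remaining expectations are over the seeds.

Note that K²mω = K²ν²nd. Summing over edges gives E‖U^F‖_F² ≤ C for all three F. For an edge uv and indices i, j, the corresponding entry is present in U^G but zeroed in Û with probability at most 2K(C₀ν)³ + o(ν²). Hence

$$E\|U^G-\hat U\|_F^2\le CKb+o(1).$$

Counting walks of length at most ℓ that use an edge of G △ G′ gives

$$\sum_u|B_G(u)\,\triangle\,B_{G'}(u)|\le C\delta nd^\ell .$$

Suppose U^G and U^{G′} differ at ((i,u),(j,v)). Then uv ∈ G ∪ G′, and s_i and t_j meet the G-ball or the G′-ball of u and of v, respectively. Moreover, either uv ∈ G △ G′, or one of s_i, t_j meets the symmetric difference of its two balls. Since s_i and t_j are independent, summing gives

$$E\|U^G-U^{G'}\|_F^2\le C\delta .$$

By Markov's inequality, (3) and (7), we may assume that all ‖U^F‖_F ≤ C₁ and that

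$$\lambda(U^{G'}/C_1)\le C\big(K^{-1/2}+\sqrt{Kb}+\sqrt\delta\big)\le c\gamma^2 .$$

So the conclusion of Lemma 3 holds.

**Step 3: most vertices have many neighbours near the seeds.** Define

- 𝒩 = {(i,v) : v ∈ V(I) is left and s_i meets B_I(v)};
- ℳ = {(j,v) : v ∈ V(I) is right and t_j meets B_I(v)}.

For u ∈ V(I), let x(u) count the (j,v) ∈ ℳ with uv ∈ I. Let y(u) count the (i,v) ∈ 𝒩 with uv ∈ I. Each is a sum of K independent terms with mean at least (εd/3)(c₀ν/2). We define c₁ by writing this quantity as 2c₁ω.

To bound the second moment of one term, distinguish whether two neighbours of u are reached by different seeds of the tuple or by the same seed. This gives the bound

$$(2d)^2(C_0\nu)^2+\frac rn\Big\|\sum_{k=1}^{\ell+1}G^ke_u\Big\|_2^2 .$$

By (2) and induction, ‖G^ke_u‖₂ ≤ C(d^k/√n + d^{k/2}). Since ω = rd^{ℓ+1}/n ≥ 1, the second moment is at most Cω². Chebyshev's inequality yields

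$$P\big(x(u)<c_1K\omega\big)\le C/K,\qquad P\big(y(u)<c_1K\omega\big)\le C/K.\tag{9}$$

**Step 4: most true pairs have a high score.** Let 𝒯 be the set of (i,u) ∈ 𝒩 with ((i,u),(i,u)) ∉ 𝓛. Apply Lemma 3 with P = diag(1_𝒯) and Q the identity. All entries are nonnegative and I ⊂ G′ ∩ H, so

$$\frac1{K^2m\omega}\sum_{(i,u)\in\mathcal T}x(u)\le\langle U^H,PU^{G'}\rangle\le C_1^2\gamma .$$

Thus at most CγKm elements of 𝒯 have x(u) ≥ c₁Kω.

Membership in 𝒩 depends only on the s_i, while x(u) depends only on the t_j. By (9), the expected number of (i,u) ∈ 𝒩 with x(u) < c₁Kω is at most Cm. So we may assume

$$|\mathcal T|\le C(\gamma+1/K)Km .$$

Every pair counted by y(u) that lies outside 𝒯 is also counted by score(u,u). Each element of 𝒯 is counted by y(u) for at most 2d vertices u. Hence at most 2d|𝒯|/h ≤ C(γ+1/K)n vertices lose more than h pairs. By (9), we may also assume that y(u) ≥ 2h for all but Cn/K vertices of I. So score(u,u) ≥ h for all but εn vertices of I.

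**Step 5: the lists are short.** We have E|𝒵(w)| ≤ CKω. For large C₂ we may therefore assume that at most εn vertices are heavy.

Call u *dirty* if there are more than h/2 pairs (i,v) such that uv ∈ G′∖G and s_i meets B_{G′}(v). The expected number of such pairs, summed over u, is at most CδKωn. So we may assume that at most εn vertices are dirty.

Fix a non-heavy w. Let S_w be the set of v such that ((i,v),(i,z)) ∈ 𝓛 for some (i,z) ∈ 𝒵(w). Then |S_w| ≤ ΛC₂Kω. A non-dirty u with score(u,w) ≥ h has at least h/(2K) = c₁ω/4 G-neighbours in S_w.

Suppose there were k₀ such vertices u. They would have at least k₀c₁ω/4 incidences with S_w. The vertices of S_w adjacent to at most two of them account for at most 2|S_w| ≤ k₀c₁ω/8 of these. So at least c₁ω/8 vertices of S_w would be adjacent to three or more. Some triple would then have at least c₁ω/(8k₀³) common neighbours. Since k₀ does not depend on b, this contradicts (8) for small b.

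The lists of the non-dirty vertices therefore have total length below k₀n, and at most εn of them are emptied. We have excluded at most εn vertices for each of four reasons: low score, heavy, dirty, or an overlong list. This proves (6).

In each of §5.1 and §5.2 we discarded fewer than twenty events, each of probability at most 0.01. This proves Proposition 8. ∎

## 6. Proof of Theorem 1

We show how to maximize val, up to O(ε)nd, over partial injections that respect given lists of size at most Λ′. The constants in O(ε) are absolute, and we take δ ≤ ε.

**Cleaning the graph.** Put k = ⌊1/a⌋+1. For symmetric F, write ‖F‖_{2k} = (tr F^{2k})^{1/2k} for the Schatten norm. For large n,

$$\|G\|_{2k}\le\|G^+\|_{2k}\le d+3\sqrt d\,n^{1/2k}\le2d .$$

By convex programming, find a symmetric Ĝ with entries in [0,1] such that ‖Ĝ‖_{2k} ≤ 3d and Σ|Ĝ_{uv} − G′_{uv}| ≤ 3δnd. The graph G satisfies both inequalities with slack, so this can be done in polynomial time. Then Σ|Ĝ_{uv} − G_{uv}| ≤ 5δnd.

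**Reducing the dimension.** Index a symmetric matrix W by the pairs (u,w) with w ∈ L(u), and set

$$W_{(u,w),(v,z)}=(\hat G_{uv}-\theta)\,H_{wz}\,1\{u\ne v\}.$$

Partial injections σ that respect the lists are the matchings in the bipartite graph of these pairs. The indicator vector x of σ satisfies ‖x‖₂² ≤ n and |xᵀWx − val(σ)| ≤ 5δnd.

In absolute value, W is entrywise dominated by a principal submatrix of (Ĝ+qJ) ⊗ J_{Λ′}. So ‖W‖_{2k} ≤ 4Λ′d. Hence the number R of eigenvalues exceeding εd in absolute value is at most the constant (4Λ′/ε)^{2k}. Let Φx ∈ ℝ^R be the coordinates of x along the corresponding unit eigenvectors. For matchings x and x′,

$$\|\Phi x-\Phi x'\|_2\le\frac{\varepsilon\sqrt n}{\Lambda'}\quad\Longrightarrow\quad|x^TWx-x'^TWx'|\le10\varepsilon nd.\tag{10}$$

Take an ε√n/(4Λ′)-net of the ball of radius √n in ℝ^R. It has constant size. For each net point, use convex programming to find a fractional matching x\* whose image Φx\* is nearest to that point, up to additive error 1. For some net point, Φx\* is within ε√n/(2Λ′)+1 of the image of an optimal matching.

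**Rounding.** By the Birkhoff and Carathéodory theorems, we can efficiently write Φx\* as a convex combination of the images of R+1 matchings. We merge these two at a time.

To merge x and x′ with relative weights t and 1−t, keep their common edges. Their symmetric difference consists of paths and cycles. Delete O(√n) edges so that each component has at most √n edges. Independently in each component, keep the edges of x with probability t and those of x′ otherwise.

The result is a matching. Since the rows of Φ are unit vectors, each coordinate of its image has variance at most √n, and bias O(n^{1/4}) relative to Φ(tx+(1−t)x′). After R merges we whp have a matching whose image is within o(√n) of Φx\*. By (10), one of the resulting partial injections σ is optimal up to O(ε)nd.

**Completing the permutation.** Extend each σ to a permutation uniformly at random. If θ = 0, this cannot lower val.

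If θ = q, put Ḡ = G − q(J − Id), and let T be the complement of dom σ. The expected change in val has the form 1_TᵀḠg for a vector g with entries in [0,2]. It is therefore O(n√d) = o(nd). Since |val| ≤ 3nd always, the loss is at most εnd with probability Ω(ε).

**Conclusion.** Apply Proposition 8 with π an optimal permutation. One run of the list procedure, followed by the steps above, produces a permutation within O(ε)nd of optimal with probability Ω(εn^{−C′}).

Repeat n^{C′+2} times, and output the permutation with the largest ov_{G′,H}. This objective differs from ov_{G,H} by at most δnd. Rescaling ε proves Theorem 1. ∎

## 7. Proof of Theorem 2

Rename the vertices so that π\* is the identity.

**Part 1.** Suppose a permutation σ moves k vertices. The set 𝓔 of vertex pairs moved by σ has size at least k(n−2)/2. Since σ permutes 𝓔, we have Σ_𝓔 p_e p_{σe} ≤ Σ_𝓔 p_e². Hence

$$E\,\mathrm{ov}_{G,H}(\mathrm{id})-E\,\mathrm{ov}_{G,H}(\sigma)\ \ge\ \rho\sum_{e\in\mathcal E}p_e(1-p_e)\ \ge\ \frac{\rho\kappa}4\,kd-o(nd).$$

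Properly 3-colour the cycles of σ on vertex pairs. This splits ov(σ) = Σ_e G_eH_{σe} into three sums of independent Bernoulli variables, each with mean at most nd. By Bernstein's inequality, a deviation of nd^{3/4} has probability exp(−Ω(n√d)). So whp ov(σ) = E ov(σ) + o(nd) for all n! permutations at once.

Whp H′ has at most 2nd edges. Theorem 1 applied to (G′,H′) gives π̂ with

$$\mathrm{ov}_{G,H}(\hat\pi)\ge\mathrm{ov}_{G,H}(\mathrm{id})-(\varepsilon+2t)nd .$$

So π̂ moves at most (4ε+8t+o(1))n/(ρκ) vertices. Take ε = ηρκ/5.

**Part 2.** Put μ = ρκ/4. Let θ′ = q if the algorithm is in the case q > q₀, and θ′ = 0 otherwise; we may take q₀ ≤ μ. Let A and A′ be G and G′ with θ′ subtracted from each off-diagonal entry. Whp,

$$\sum_vA_{uv}(H_{uv}-H_{wv})\ge\mu d\qquad\text{for all }u\ne w.\tag{11}$$

Indeed, the mean of this sum is at least (ρ/2−o(1))d when θ′ = q, and at least (ρκ−q₀−o(1))d when θ′ = 0. The terms with v ∉ {u,w} are bounded and independent, with total variance O(d). So (11) follows from Bernstein's inequality.

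For small δ, part 1 supplies a permutation σ whose set S of errors has size at most μn/16. By linear assignment, compute a permutation σ′ maximizing

$$\sum_{u,v}A'_{uv}H'_{\sigma'(u)\sigma(v)} .$$

Let S′ be its set of errors. Comparing σ′ with the identity gives

$$\sum_{u\in S'}\sum_vA'_{uv}\big(H'_{u\sigma(v)}-H'_{\sigma'(u)\sigma(v)}\big)\le0 .$$

Replacing A′ and H′ by A and H changes each inner sum by at most 3δd. Then replacing σ by the identity changes it by at most 2Σ_{v∈S}(G_{uv}+q). By (11) and (1),

$$(\mu-3\delta)d\,|S'|\le4q|S||S'|+6\sqrt{d|S||S'|}.$$

For δ ≤ μ/12, this gives |S′| ≤ 144|S|/(μ²d). Given (1) and (11), the argument is deterministic, so it can be iterated. Since d ≥ n^a, no errors remain after ⌊1/a⌋+1 rounds. ∎
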